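\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\prf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\poly}{\mathrm{poly}(n)}

\begin{document}

\title{Nuclearity and the Split Property for Wedges\\ in the Weakly Coupled $P(\phi)_2$ Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nuclearity conditions limit the number of local degrees of freedom of a quantum field theory. They have been checked for free, conformal and some integrable models, but to our knowledge for none of the polynomial models of constructive field theory. We prove that the weakly coupled $P(\phi)_2$ theory in infinite volume satisfies modular nuclearity for wedges, at every distance and with approximation numbers that decay faster than any power. The split property for wedges and energy nuclearity follow. The proof bounds the modular map by a ratio of partition functions on glued surfaces. The multiscale loop vertex expansion writes their logarithms as sums over trees, and the divergent parts cancel once these trees are lifted to a common covering plane.
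\end{abstract}

\section{Introduction}

Haag and Swieca \cite{HS} proposed that in a physically reasonable field theory the states of bounded energy localized in a bounded region $O$ should form a compact set. Buchholz and Wichmann \cite{BWi} sharpened this by requiring the map $A\mapsto e^{-\beta H}A\Omega$ on the algebra of $O$ to be nuclear. With a suitable bound on the nuclear norm, this yields the split property \cite{BWi,BDF} and thermal equilibrium states \cite{BJ}.

Buchholz, D'Antoni and Longo \cite{BDL1,BDL2} introduced a variant in which a modular operator replaces the Hamiltonian. In two dimensions it can hold even for wedges, which are unbounded. It then implies the split property for wedges \cite{BL}. M\"uger \cite{Mu} showed that this property, together with Haag duality, excludes nontrivial localized superselection sectors, and it is expected to hold in massive models generally. Modular nuclearity also bounds the entanglement of the vacuum \cite{HoS}.

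These conditions have been verified in models with an explicit description: free fields \cite{BWi,BL,LS}, conformal nets with a trace class condition \cite{BDL3}, and certain models with a factorizing S-matrix, in general above a minimal distance \cite{Le,AL}. The $P(\phi)_2$ theories \cite{GJ,GJS} have no such description. They are locally Fock \cite{GJ3}, so they inherit the split property for \emph{bounded} regions from the free field \cite{Bu}. That argument says nothing about wedges and gives no nuclear bound. As far as we know, both questions have remained open for these models.

The multiscale loop vertex expansion (MLVE) of Gurau and Rivasseau \cite{GR} factorizes an interaction over slices and applies two forest formulas \cite{BK,AR} in turn. The first is Bosonic. The second is Fermionic and enforces a hard core: a slice occurs at most once in a Bosonic block. The outcome is a single sum over two-level trees, which takes the place of a cluster expansion followed by a Mayer expansion. It was tested in \cite{GR} on a vector model and has since been applied to $\phi^4_2$ \cite{RW,Ri}.

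In this paper we use it to prove modular nuclearity for wedges, the split property for wedges and energy nuclearity for every weakly coupled $P(\phi)_2$ theory. Elliptic coordinates turn the plane, cut along two half-lines, into a strip. The mass grows exponentially along this strip, so the infinite volume limit becomes an ultraviolet limit, and our slices are the corresponding phase space cells. We cut the strip into slabs and bound the modular map by partition functions on their doubles. Two features of the MLVE then do the work. The hard core keeps a H\"older exponent bounded, however large the block. And trees lift to covering spaces, so that different surfaces can be compared term by term. We do not need the intermediate field.

Several other ideas are borrowed. Gluing amplitudes along curves is Segal's picture, established for $P(\phi)_2$ by Pickrell \cite{Pi}. Isolating the graphs that wind around a cylinder goes back to L\"uscher \cite{Lu}. Our H\"older bound is a form of the checkerboard estimate \cite{GRS}, which we derive from \cite{CDP}. The passage from modular to energy nuclearity is in the spirit of \cite{BDL2}.

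Section \ref{sec:model} describes the model and the expansion and states the two theorems. Section \ref{sec:proof} proves them. Three appendices contain the jungle formula and the local estimates.

\section{The Model}\label{sec:model}

Let $P$ be a real polynomial of even degree $p$ with positive leading coefficient. We consider the interaction $\lambda:\!P(\phi)\!:$ with $\lambda\ge0$, in units where the bare mass is $1$. The time zero fields $\varphi,\pi$ define Weyl operators $\sw(f,g)=e^{i\varphi(f)}e^{i\pi(g)}$ for real $f,g\in C_c^\infty(\R)$. Let $\mathfrak W_s$ be the linear span of those with supports in $(s,\infty)$. The Weyl algebra is simple \cite{Sl}, so its elements have the same norm in every representation. We take two facts from the literature.

\begin{itemize}
\item[(F1)] For small $\lambda$ the vacuum $\omega=\langle\Omega,\cdot\,\Omega\rangle$ is a limit of ground states of the spatially cutoff Hamiltonians. Its representation satisfies the Wightman and Haag--Kastler axioms, with a unique vacuum and a mass gap $m_1>0$. The algebra of the double cone over an interval is generated by the Weyl operators supported in that interval \cite{GJ3,GJS,GJ}.
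\item[(F2)] Let $\cM_s=\mathfrak W_s''$ be the algebra of the wedge $x>s+|x^0|$, and let $\Delta,J$ be the modular operator and conjugation of $(\cM_0,\Omega)$. Then $\Delta^{iz}$ implements the boost of rapidity $-2\pi z$, and $J$ implements the reflection through the origin \cite{BW,DF}.
\end{itemize}

In particular $j(A)=JAJ$ is the antilinear automorphism with $j(\sw(f,g))=\sw(-\check f,\check g)$, where $\check f(x)=f(-x)$. We study the maps
\[
\Xi_s(A)=\Delta^{1/4}A\Omega\quad(A\in\cM_s),\qquad\qquad
\Theta_{\beta,r}(A)=e^{-\beta H}A\Omega\quad(A\in\mathcal A(O_r)),
\]
where $O_r$ is the double cone over $(-r,r)$. Since $\Delta^{1/2}A\Omega=j(A^*)\Omega$,
\begin{equation}\label{gram}
\|\Xi_s(A)\|^2=\omega\bigl(A\,j(A)\bigr).
\end{equation}
For a linear map $T$, let $\sa_i(T)$ be its distance in norm to the maps of rank less than $i$. We call $T$ $\kappa$-nuclear if it is a sum of rank one maps $T_k$ with $\sum\|T_k\|^\kappa<\infty$. For $\kappa=1$ we say nuclear, and the infimum of the sum is the nuclear norm $\|T\|_1$.

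Throughout, $K$ and $c$ denote positive constants depending only on $P$, while $K_s$ and $c_s$ may also depend on $s$. We write $\poly$ for a quantity bounded by $K_sn^K$.

\paragraph{The strip.}
Fix $s>0$ and put $x+i\tau=\Phi(\xi+it)=s\cosh(\xi+it)$, where $\tau$ is the Euclidean time. The strip $0\le t\le\pi$ covers the plane. Its two edges are folded by $\xi\sim-\xi$ onto the half-lines $\tau=0$, $\pm x\ge s$, and $\xi>0$ corresponds to $\tau>0$. The free action becomes
\[
\frac12\int\Bigl(|\nabla\phi|^2+(M^2+s^2\sin^2t)\,\phi^2\Bigr)d\xi\,dt,\qquad M(\xi)=s|\sinh\xi| .
\]
We treat the term $s^2\sin^2t$ as part of the interaction. Let $C=(-\nabla^2+M^2)^{-1}$ on the whole $(\xi,t)$ plane, which we call the \emph{cover}. Let $C_0=(-\nabla^2+1)^{-1}$ be the physical covariance. Comparison with a harmonic oscillator shows that the eigenvalues of $-\partial_\xi^2+M^2$ satisfy
\begin{equation}\label{freq}
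E_k^2\ge s(2k+1),\qquad k\ge0 .
\end{equation}

Fix an integer $n\ge2$, and set $\epsilon=\pi/2n$ and $S_j=\R\times[(j-1)\epsilon,j\epsilon]$. We define $n+1$ surfaces $\Sigma=\Gamma\backslash\R^2$, each with a \emph{profile} $\eta(t)$. For $j\ge1$, the profile $\eta_j$ is the folding of $\R$ onto $[(j-1)\epsilon,j\epsilon]$ by reflections in the points of $\epsilon\mathbb Z$.
\begin{itemize}
\item $\Sigma_0$ is the physical plane. Here $\Gamma$ is generated by the half-turns about $(0,0)$ and $(0,\pi)$, and $\eta_0(t)=t$.
\item $\Sigma_1$ is the double of the folded slab $S_1$. Here $\Gamma$ is generated by the half-turns about $(0,0)$ and $(0,2\epsilon)$, and the profile is $\eta_1$.
\item $\Sigma_j$, for $2\le j\le n$, is the double of $S_j$. Here $\Gamma$ is generated by $t\mapsto t+2\epsilon$, and the profile is $\eta_j$.
\end{itemize}
On each surface we take the Gaussian field with covariance $C_\Gamma(u,v)=\sum_{\gamma\in\Gamma}C(u,\gamma v)$ and the interaction
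\begin{equation}\label{V}
V=\int_\Sigma\Bigl[\tfrac12s^2\sin^2\eta\;1_{|\xi|\le R'}:\!\phi^2\!:\;+\;\lambda s^2(\sinh^2\xi+\sin^2\eta)\,1_{|\xi|\le R}:\!(e^{\frac12\zeta\partial^2}P)(\phi)\!:\Bigr]d\xi\,dt .
\end{equation}
Wick ordering in \eqref{V} always refers to $C$. The function $\zeta$ is
\[
\zeta(\xi,\eta)=\tfrac1{4\pi}\log\bigl(s^2\sinh^2\xi+s^2\sin^2\eta\bigr)+C^{\rm reg}(\xi)-C_0^{\rm reg},
\]
where ``reg'' denotes the diagonal value after subtraction of $-\frac1{2\pi}\log|u-v|$. On $\Sigma_0$, $\zeta$ is the diagonal value of $C(u,v)-C_0(\Phi u,\Phi v)$. Hence the second term of \eqref{V} is there the physical interaction in the ellipse $|\xi|\le R$. We write $Z_j=\E_{\Sigma_j}e^{-V}$.

\paragraph{The slices.}
Let $i_0$ be a large integer, depending on $s$ but not on $n$. For $i\ge i_0$ let $\xi_i$ be the least positive multiple of $\epsilon2^{-i_0}$ with $M(\xi_i)\ge2^i/\epsilon$. Tile the bands $\xi_i\le|\xi|<\xi_{i+1}$ by squares of side $\epsilon2^{-i}$, aligned with the slabs. We call these squares \emph{cells}. The remaining region $N=\{|\xi|<\xi_{i_0}\}$ is the \emph{core}, and we tile it by squares of side $\epsilon2^{-i_0}$. A \emph{tile} is a square of either kind, and $\ell_Q$ is its side. Each group $\Gamma$ permutes the tiles freely, and each surface has $\poly$ core tiles.

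As a regularization we cut each tile into $4^l$ equal squares. We replace $\phi$ by its average $\phi_l$ over these, Wick ordered with its variance for $C$. All bounds will be uniform in $l$, $R$ and $R'$. With $V_Q$ the part of $V$ in $Q$ and $W_Q=e^{-V_Q}-1$, we have
\[
e^{-V}=e^{-V_N}\prod_{\text{cells }Q}(1+W_Q),
\]
and only finitely many $W_Q$ are nonzero.

\paragraph{The expansion.}
For a Gaussian field of covariance $G$, the two-level jungle formula of \cite{GR} reads
\begin{align}
\log\E\prod_Q(1+W_Q)&=\sum_{k\ge1}\frac1{k!}\sum_{\cJ}\;\sum_{\bQ=(Q_1,\dots,Q_k)}\mathsf A(\cJ,\bQ),\label{jungle}\\
\mathsf A(\cJ,\bQ)&=\int dw\;\mathsf Y_\cJ(w,\bQ)\;\E_{X(w)}\Bigl[\prod_{(a,b)\text{ Bosonic}}\langle\partial_a,G\,\partial_b\rangle\prod_{a=1}^kW_{Q_a}(\phi^a)\Bigr].\nonumber
\end{align}
It is valid when the right side converges absolutely (Appendix \ref{app:jungle}). The notation is as follows.
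\begin{itemize}
\item $\cJ$ is a tree on $\{1,\dots,k\}$ whose edges are marked Bosonic or Fermionic. Each edge has a parameter $w\in[0,1]$. The components formed by the Bosonic edges are the \emph{blocks}.
\item The replica $\phi^a$ lives on $Q_a$, and $\partial_a$ is the derivative with respect to it. The covariance between $\phi^a$ and $\phi^b$ is $X_{ab}G$. The matrix $X(w)$ is positive, has unit diagonal, and vanishes between different blocks.
\item The Grassmann factor $\mathsf Y$ depends on $\bQ$ only through the set of equalities $Q_a=Q_b$, and $|\mathsf Y|\le2^k$. It vanishes unless the labels within each block are distinct and the two ends of each Fermionic edge have the same label.
\end{itemize}

We can now state our results.

\begin{theorem}\label{thm1}
There are $\lambda_0,\delta>0$, depending only on $P$, such that for $0\le\lambda\le\lambda_0$ and every $s>0$
\[
\sa_i(\Xi_s)\le K_s\exp\bigl(-c_s(\log i)^{1+\delta}\bigr),\qquad i\ge1 .
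\]
In particular $\Xi_s$ is $\kappa$-nuclear for every $\kappa>0$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $0\le\lambda\le\lambda_0$.
\begin{itemize}
\item[(i)] For every $s>0$ there is a type I factor between $\cM_s$ and $\cM_0$.
\item[(ii)] For all $\beta,r>0$ the map $\Theta_{\beta,r}$ is nuclear, and
$\log\|\Theta_{\beta,r}\|_1\le K\bigl(1+\frac{1+r}\beta\bigr)^{1/\delta}$.
\item[(iii)] For $s\ge1$, $\|\Xi_s\|_1\le1+Ke^{-m_1(s-1)}$.
\end{itemize}
\end{theorem}

The relative entropy of entanglement of the vacuum between two half-lines at distance $s$ is at most $\log\|\Xi_s\|_1$ \cite{HoS}. It is therefore finite for all $s>0$ and decays exponentially in $s$.

\section{Proof of the Theorems}\label{sec:proof}

Subsection \ref{s:tree} bounds the trees. Subsection \ref{s:lift} compares the partition functions $Z_j$. Subsections \ref{s:weyl} and \ref{s:glue} relate them to the modular map, and subsection \ref{s:final} completes the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is deduced in subsection \ref{s:energy}.

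\subsection{The sum over two-level trees}\label{s:tree}

Let $\tilde M=(M^2+s)^{1/2}$, and let $D$ be the distance on the cover for the line element $\tilde M\,(d\xi^2+dt^2)^{1/2}$. Let $\rho$ be the $D$-distance to the axis $\xi=0$. For tiles, $D$ and $\rho$ are evaluated at the centres. Let $\|h\|_Q$ be the $L^{2p}$ norm of a complex function $h$ for the normalized measure on $Q$. The following local estimates are proved in Appendices \ref{app:cov} and \ref{app:nelson}.

\begin{lemma}\label{local}
Let $\lambda\le\lambda_0\le1$ and $q<\infty$, and let $i_0$ be large depending on $s$ and $\lambda_0$. The constants $K$ below do not depend on $\lambda_0$; in (c) they may depend on $q$.
\begin{itemize}
\item[(a)] On a cell, $M$, $\rho$ and $1/\ell_Q$ are comparable, and $D(u,v)\ge c\rho(u)\min(1,|u-v|)$ for $u$ in a cell. At most $K(1+r)^4$ cells lie within distance $r$ of a given cell.
\item[(b)] For distinct cells, $C|_{Q\times Q'}=\int h\otimes h'\,d\mathfrak p(h,h')$, where $\|h\|_Q,\|h'\|_{Q'}\le1$ and $\mathfrak p$ has mass at most $Ke^{-D(Q,Q')/2}$. If one of the two is a core tile, the same holds with $\poly$ in place of $K$.
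\item[(c)] Let $\phi$ have covariance $(1-z)C+zC_\Gamma$ with $0\le z\le1$. Let $Q$ be a cell and $\|h\|_Q\le2$. Then
\[
\|W_Q(\phi+h)\|_q\le K\lambda_0,\qquad\|(W_Q-W'_Q)(\phi+h)\|_q\le K_s\,\rho(Q)^{-2},
\]
where $W_Q'$ is built with any other profile. If $z=1$ and $\|h\|_Q\le\poly$ on every core tile, then
\[
\|V_N(\phi+h)\|_q\le\poly,\qquad\|e^{-V_N(\phi+h)}\|_q\le e^{\poly}.
\]
All these random variables converge in $L^q$ as $l\to\infty$.
\end{itemize}
\end{lemma}

The hard core enters through the next lemma.

\begin{lemma}\label{holder}
There is an absolute constant $q$ with the following property. Let $G$ be $C$ or $C_\Gamma$, and let the labels within each block be distinct cells of the cover or of $\Sigma$, respectively. Then
\[
\E_X\prod_a|F_a(\phi^a)|\le\prod_a\|F_a\|_q .
\]
On $\Sigma$ one label may be the whole core. The bound also holds for $G=(1-z)C+zC_\Gamma$ if the cells in each block are distinct modulo $\Gamma$.
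\end{lemma}

\prf Blocks are independent, so we consider one. By Theorem 1(i) of \cite{CDP}, the inequality holds for centred jointly Gaussian vectors whose covariance matrix is at most $q$ times its block diagonal part.

Let $\cE(v)=\int(|\nabla v|^2+M^2v^2)$. Choose $0\le\chi_a\le1$ equal to $1$ on $Q_a$, with $|\nabla\chi_a|\le KM$ and with support within a quarter of a cell side from $Q_a$. The labels are distinct, so these supports have bounded overlap. Hence $\sum_a\cE(\chi_av)\le q\,\cE(v)$ for an absolute constant $q$. For $f_a$ supported in $Q_a$,
\[
\Bigl|\sum_a\langle f_a,v\rangle\Bigr|^2=\Bigl|\sum_a\langle f_a,\chi_av\rangle\Bigr|^2\le q\,\cE(v)\sum_a\langle f_a,Gf_a\rangle .
\]
The supremum over $v$ gives $G\le q\,\mathrm{diag}\,G$. This inequality is preserved by convex combinations, and by the Schur product with a positive matrix $X$ of unit diagonal. \qed

Consider an amplitude on the cover. Insert Lemma \ref{local}(b) on each Bosonic edge. A vertex of degree $d_a$ then carries at most $d_a$ derivatives, in directions of norm at most $1$. Cauchy's formula on circles of radius $1/d_a$ bounds its $L^q$ norm by $e^{d_a}d_a!\,K\lambda_0$. Fermionic edges have $D=0$. Lemma \ref{holder} and the triangle inequality now give, for any two vertices $a,b$,
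\begin{equation}\label{amp}
|\mathsf A(\cJ,\bQ)|\le\mathsf T(\cJ,\bQ)\,e^{-D(Q_a,Q_b)/4},\qquad
\mathsf T=(K\lambda_0)^k\prod_{a'}d_{a'}!\prod_{(a',b')\in\cJ}e^{-D(Q_{a'},Q_{b'})/4}.
\end{equation}
Two additional derivatives only change the value of $K$.

There are $2^{k-1}$ markings of a tree. By Cayley's formula, for $k\ge2$,
\[
\sum_{\text{trees}}\prod_a d_a!=(k-2)!\binom{3k-3}{k-2}\le k!\,8^k .
\]
We fix the label of any one vertex and sum the others from the leaves inwards, using Lemma \ref{local}(a). For small $\lambda_0$ this gives
\begin{equation}\label{sum}
\sum_{k\ge1}\frac{k^2}{k!}\sum_\cJ\;\max_a\;\sup_{Q_a}\sum_{(Q_b)_{b\ne a}}\mathsf T(\cJ,\bQ)\le K\lambda_0 .
\end{equation}
The choice of $\lambda_0$ depends only on $P$, and not on $s$ or $n$. The expansion on $\Sigma$ converges for the same reason, since a line $C_\Gamma$ is a sum of lines $C$.

The same proofs give \eqref{amp} and \eqref{sum} for the covariance $C_0$ and the physical interaction. In that case the cells are unit squares, $M=1$, the distance is Euclidean and there is no core.

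\subsection{Lifting the trees}\label{s:lift}

Each $\log Z_j$ contains a term of the order of the area of the cutoff region. The next proposition says that all terms which grow with the cutoffs cancel.

\begin{prop}\label{ratio}
Uniformly in $R$ and $R'$,
\[
Z_1Z_2\cdots Z_n\le e^{\poly}\,Z_0 .
\]
\end{prop}

\prf By Lemma \ref{local}(c) it is enough to prove this uniformly in $l$. We proceed in three steps.

\emph{The core.} Let $Z_j'=\E_{\Sigma_j}\prod_Q(1+W_Q)$, and let $\E'$ be the normalized expectation with this weight. Let $F$ be $V_N$ or $e^{-V_N}$. Add the label $N$ to \eqref{jungle}, with $W_N=zF$, and take the coefficient of $z$. This expresses $\E'F$ as the sum of the terms in which exactly one vertex has the label $N$.

By Lemma \ref{local}(a,b), the lines from $N$ to all cells have total mass at most some $B=\poly$. At the vertex $N$ we use Cauchy circles $B$ times larger, which divides the mass of each such line by $B$. Rooting the tree at that vertex, we find
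\[
|\E'F|\le K\sup\bigl\{\|F(\phi+h)\|_q:\ \|h\|_Q\le B\text{ on every core tile}\bigr\}.
\]
Now $Z_j/Z_j'=\E'e^{-V_N}\ge e^{-\E'V_N}$. Lemma \ref{local}(c) therefore gives $|\log Z_j-\log Z_j'|\le\poly$.

\emph{Windings.} In the expansion of $\log Z_j'$, lift $Q_1$ to a fundamental domain and lift the other labels one by one along the tree. A Fermionic edge has a unique lift with equal ends. For a Bosonic edge, the sum over $\gamma$ in $C_\Gamma$ is a sum over the lifts of the next label. Hence
\begin{equation}\label{lifted}
\log Z_j'=\sum_k\frac1{k!}\sum_\cJ\;\sum_{\bQ\bmod\Gamma}\mathsf A_\Gamma(\cJ,\bQ).
\end{equation}
Here $\bQ$ is a sequence of cells of the cover, on which $\Gamma$ acts simultaneously, and the edges of $\mathsf A_\Gamma$ are those of the cover amplitude $\mathsf A$. Two differences remain. In $\mathsf A_\Gamma$ the Grassmann factor sees equalities modulo $\Gamma$, and the replicas have covariance $X_{ab}C_\Gamma$. Both amplitudes obey \eqref{amp}. We claim that
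\begin{equation}\label{wind}
|\mathsf A_\Gamma-\mathsf A|\le\mathsf T\sum_{a,b}\sum_{\gamma\ne1}e^{-D(Q_a,Q_b)/4-D(Q_a,\gamma Q_b)/2}
\le k\,\mathsf T\sum_a\sum_{\gamma\ne1}e^{-D(Q_a,\gamma Q_a)/4}.
\end{equation}
The second inequality is the triangle inequality. For the first there are two cases.

If $Q_a=\gamma Q_b$ for some $a,b$ and some $\gamma\ne1$, we bound the two amplitudes separately by \eqref{amp}. Otherwise their Grassmann factors coincide. We then give the replicas the covariance $X_{ab}((1-z)C+zC_\Gamma)$. The derivative in $z$ inserts
\[
\tfrac12\sum_{a,b}X_{ab}\langle\partial_a,(C_\Gamma-C)\,\partial_b\rangle .
\]
This is a sum over $\gamma\ne1$ of additional lines between the distinct cells $Q_a$ and $\gamma Q_b$. Lemmas \ref{local} and \ref{holder} apply for every $z$, and \eqref{wind} follows.

In the term $a$ of \eqref{wind} we place $Q_a$ in the fundamental domain and use \eqref{sum}. By Lemma \ref{local}(a), $D(Q,\gamma Q)\ge c\epsilon\rho(Q)$ for $\gamma\neq1$, so the sum over $\gamma$ is at most $Ke^{-c\epsilon\rho(Q)}$. A slab contains at most $K\epsilon r$ cells with $r\le\rho<r+1$. Replacing $\mathsf A_\Gamma$ by $\mathsf A$ in \eqref{lifted} therefore costs at most $K\sum_{r\ge1}\epsilon r\,e^{-c\epsilon r}\le Kn$ per slab.

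\emph{Seams.} Write $\mathsf A^\eta$ for the cover amplitude with profile $\eta$, and put
\[
\mathsf F_j=\sum_k\frac1{k!}\sum_\cJ\;\sum_{\bQ:\,Q_1\subset S_j}\mathsf A^{\eta_j}(\cJ,\bQ),\qquad1\le j\le n .
\]
For $j\ge1$, a fundamental domain of $\Sigma_j$ consists of $S_j$ and its mirror image. The first two steps thus give
\begin{equation}\label{Fj}
|\log Z_j-2\mathsf F_j|\le\poly .
\end{equation}
For $\Sigma_0$ we use the symmetry $t\mapsto\pi-t$. Up to an error $\poly$, $\log Z_0$ is twice the sum over $1\le j\le n$ of the same expressions, with $\eta_0$ in place of $\eta_j$.

These two profiles agree on $S_j$. Change the profile one vertex at a time. Only vertices with $Q_a\not\subset S_j$ contribute, and each contributes at most $K_s\rho(Q_a)^{-2}\,\mathsf T\,e^{-D(Q_1,Q_a)/4}$. We have
\[
\rho(Q_1)\le\rho(Q_a)\bigl(1+D(Q_1,Q_a)\bigr),\qquad D(Q_1,Q_a)\ge D(Q_1,\partial S_j).
\]
By \eqref{sum} the total change is therefore at most
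\[
K_s\sum_{Q\subset S_j}\rho(Q)^{-2}e^{-D(Q,\partial S_j)/8}\le K_s\sum_{r\ge1}r^{-2}.
\]
For the last inequality, note that the cells with $r\le\rho<r+1$ form a bounded number of rows across the slab. In a row, the $m$-th cell from the nearer edge is at distance at least $cm$ from $\partial S_j$.

Thus $|\log Z_0-2\sum_j\mathsf F_j|\le\poly$. Together with \eqref{Fj} this proves the proposition. \qed

\subsection{Weyl operators in the functional integral}\label{s:weyl}

Consider the free field $C_0$ on the plane, or the field $C_\Gamma$ on $\Sigma_0$ or $\Sigma_1$. Let $\theta$ be the reflection $\tau\mapsto-\tau$, that is $\xi\mapsto-\xi$. Its fixed line separates the surface into two halves and splits the Dirichlet form as $\cE=\cE_++\cE_-$. By the Markov property the form $(F,F')=\E[\overline{\theta F}F']$ is positive on functionals of the closed upper half. We restrict it to functionals with all moments finite.

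Fix a smooth even function $\chi$ of compact support, equal to $1$ near $0$. With $u=g(x)\chi(\tau)$, define
\begin{equation}\label{rep}
\bigl(\varpi(f,g)F\bigr)(\phi)=\exp\Bigl(i\varphi(f)-\cE_+(\phi,u)-\tfrac12\cE_+(u,u)\Bigr)F(\phi+u).
\end{equation}
On $\Sigma_0$ and $\Sigma_1$ we only use $f,g$ supported in $|x|>s$. The two end slabs carry the coordinates $(x,\tau)$, through $\Phi$ and its mirror image. We take the support of $\chi$ so small that $u$ is supported inside these slabs.

The operators \eqref{rep} satisfy the Weyl relations by direct computation. They preserve $(\cdot,\cdot)$ by the Cameron--Martin formula
\[
\E\bigl[F(\phi+u)\,e^{-\cE(\phi,u)-\frac12\cE(u,u)}\bigr]=\E F .
\]
They therefore define a representation $\varpi$ of the Weyl algebra, and
\begin{equation}\label{normbound}
|(F,\varpi(A)F)|\le\|A\|\,(F,F).
\end{equation}
For the free field this is the Fock representation. Indeed, on the $L^2$ space of the time zero field, $\varpi(0,g)$ and $e^{i\pi(g)}$ are positivity preserving unitaries which implement the same translation of $\varphi$. Hence they coincide.

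Let $0\le\Lambda\le1$ be a $\theta$-invariant function of compact support on the plane, and let $V_\Lambda=\lambda\int\Lambda:\!P(\phi)\!:$. Using the free field, put
\[
\omega_\Lambda(A)=\frac{(F,\varpi(A)F)}{(F,F)},\qquad F=\exp(-V_{\Lambda1_{\tau>0}}).
\]
We write $\Lambda\to1$ if $\Lambda$ is eventually equal to $1$ on each compact set.

\begin{lemma}\label{vacuum}
As $\Lambda\to1$, $\omega_\Lambda(\sw(f,g))\to\omega(\sw(f,g))$.
\end{lemma}

\prf Completing the square in \eqref{rep} gives, for real $z$,
\[
\omega_\Lambda(\sw(zf,zg))=\omega_{\rm free}(\sw(zf,zg))\,\frac{\E\,e^{-V_\Lambda(\phi+zh)}}{\E\,e^{-V_\Lambda(\phi)}},\qquad
h=1_{\tau>0}u+C_0\bigl(if\delta_{\tau=0}-1_{\tau>0}(1-\nabla^2)u\bigr).
\]
The function $h$ is bounded and decays exponentially. For complex $z$ with $|z|\,\|h\|_\infty\le1$, expand the logarithms of numerator and denominator by \eqref{jungle}. By the Schwarz lemma, corresponding amplitudes differ by at most $2\mathsf T\sum_a\sup_{Q_a}|zh|$. This is summable by \eqref{sum}, uniformly in $l$ and $\Lambda$. A term no longer depends on $\Lambda$ once $\Lambda=1$ on its cells. Hence the ratio is uniformly bounded and converges on this disc.

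Up to an explicit phase, the left side is the characteristic function of $\varphi(f)+\pi(g)$. Characteristic functions which are analytic and uniformly bounded near $0$ are so in a strip. By Vitali's theorem they converge at $z=1$.

The limit does not depend on how $\Lambda\to1$. For $\Lambda=\Lambda_1(x)1_{|\tau|\le T}$ and $T\to\infty$, the Feynman--Kac formula gives the ground state with spatial cutoff $\Lambda_1$. By (F1) the limit is $\omega$. \qed

On $\Sigma_0$ define $\omega_{R,R'}$ by the same ratio, with the covariance $C_\Gamma$ and $F=\exp(-V_{\{\xi>0\}})$. By \eqref{freq}, $\sum_kE_k^{-3}<\infty$, so $C_\Gamma$ is Hilbert--Schmidt on $L^2(\Sigma_0,d\xi\,dt)$. The first term of \eqref{V} is a Wick ordered positive quadratic form. As $R'\to\infty$, its normalized Gibbs factor therefore converges in every $L^q$, $q<\infty$, to the density of the free field $C_0$.

For large $R'$, the shift of this quadratic term by $u$ supplies exactly the mass term missing from $\cE_+$ in \eqref{rep}. Hence $\omega_{R,R'}\to\omega_\Lambda$, where $\Lambda$ is the indicator of the ellipse $|\xi|\le R$. With Lemma \ref{vacuum} and \eqref{gram} we obtain
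\begin{equation}\label{limit}
\lim_{R\to\infty}\lim_{R'\to\infty}\omega_{R,R'}\bigl(A\,j(A)\bigr)=\|\Xi_s(A)\|^2,\qquad A\in\mathfrak W_s .
\end{equation}

\subsection{Gluing the slabs}\label{s:glue}

\begin{prop}\label{factor}
There are a Hilbert space, an operator $S$ on it, and a linear map $A\mapsto y_A$ from $\mathfrak W_s$ into it, such that
\[
\|y_A\|\le\|A\|,\qquad\omega_{R,R'}\bigl(A\,j(A)\bigr)=\|Sy_A\|^2 .
\]
The $i$-th singular value of $S$ is at most $\sigma_i=i^{-(n-1)/2}e^{\poly}$, uniformly in $R$ and $R'$.
\end{prop}

\prf Expand $\phi(\cdot,t)$ in the eigenfunctions of $-\partial_\xi^2+M^2$, with coefficients $y(t)=(y_k(t))$. For the covariance $C$ these are independent Ornstein--Uhlenbeck processes of frequencies $E_k$. Let $\nu$ be their stationary law, and let $\mathsf k$ be the Mehler kernel for time $\epsilon$ with respect to $\nu$. Then
\[
\|\mathsf k\|^2_{L^2(\nu\otimes\nu)}=\cZ(2\epsilon),\qquad\cZ(b)=\prod_k(1-e^{-bE_k})^{-1}\le e^{K_s/b^2},
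\]
where the inequality follows from \eqref{freq}.

On $\Sigma_j$ with $j\ge2$ the processes are periodic. At a folded edge, even modes satisfy a Neumann condition and odd modes a Dirichlet condition. A folded slab thus contributes the weight $\exp(-\frac12E_k\mathsf t_ky_k^2)$ on its other edge, with $\mathsf t_k=\tanh E_k\epsilon$ or $\coth E_k\epsilon$ respectively. Divide this weight by $\exp(-\frac12E_ky_k^2)$ and normalize it to have $\nu$-mean $1$. Its squared norm is then
\[
\frac{1+\mathsf t_k}{2\sqrt{\mathsf t_k}}=(1-e^{-4E_k\epsilon})^{-1/2}.
\]
The product over $k$ converges in $L^2(\nu)$ to a positive function $\psi_*$ of mean $1$, with $\|\psi_*\|^2=\cZ(4\epsilon)^{1/2}$.

The values of $y$ on the lines between the slabs consequently have the following densities with respect to products of $\nu$:
\[
\frac{\mathsf k(y,y')^2}{\cZ(2\epsilon)}\ \text{ on }\Sigma_j\ (j\ge2),\qquad
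\frac{\psi_*(y)^2}{\|\psi_*\|^2}\ \text{ on }\Sigma_1,\qquad
\frac1{\mathcal N}\,\psi_*(y^1)\prod_{j=2}^{2n-1}\mathsf k(y^j,y^{j-1})\,\psi_*(y^{2n-1})\ \text{ on }\Sigma_0 .
\]
Here $\mathcal N=\langle\psi_*,\mathsf k^{2n-2}\psi_*\rangle\ge1$, because $\mathsf k$ is a positive operator that fixes the constants.

Given these values the slabs are independent, and the conditional law of a slab is the same on each surface where it occurs. The interaction of a slab is a limit in probability of the same polynomials on each of them, so it is the same functional. For $2\le j\le n$ define the kernel
\[
T_j(y',y)=\mathsf k(y',y)\,\E\bigl[e^{-V_{S_j}}\bigm|y((j-1)\epsilon)=y,\ y(j\epsilon)=y'\bigr].
\]
The surface $\Sigma_j$ consists of $S_j$ and its mirror image, so
\begin{equation}\label{HS}
\|T_j\|_{\rm HS}^2=\cZ(2\epsilon)\,Z_j .
\end{equation}

For $A\in\mathfrak W_s$ put
\[
F_1=\exp(-V_{S_1\cap\{\xi>0\}}),\qquad Y_A=\theta F_1\cdot\varpi(A)F_1,\qquad\psi_A(y)=\psi_*(y)\,\E[Y_A\mid y(\epsilon)=y].
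\]
Note that $Y_A$ is a functional of the folded slab $S_1$. On $\Sigma_0$ and $\Sigma_1$, let $\vartheta$ be the reflection that exchanges the two ends, and let $F=\exp(-V_{\{\xi>0\}})$. Formula \eqref{rep} and the expression for $j$ give
\begin{equation}\label{two}
\bigl(F,\varpi(A\,j(A))F\bigr)=\E\bigl[Y_A\;\overline{\vartheta Y_A}\;e^{-V_{\rm mid}}\bigr],
\end{equation}
where $V_{\rm mid}$ is the interaction outside the two end slabs.

On $\Sigma_1$ we have $V_{\rm mid}=0$ and $(F,F)=Z_1$. There \eqref{two} and \eqref{normbound} yield
\begin{equation}\label{cap}
\|\psi_A\|^2\le\|\psi_*\|^2\,Z_1\,\|A\|^2 .
\end{equation}
On $\Sigma_0$, \eqref{two} yields
\[
\omega_{R,R'}\bigl(A\,j(A)\bigr)=\frac{\|T_n\cdots T_2\,\psi_A\|^2}{\mathcal NZ_0}.
\]
We therefore set
\[
y_A=\frac{\psi_A}{\|\psi_*\|Z_1^{1/2}},\qquad S=\|\psi_*\|\Bigl(\frac{Z_1}{\mathcal NZ_0}\Bigr)^{1/2}T_n\cdots T_2 .
\]
H\"older's inequality for Schatten quasi-norms, \eqref{HS} and Proposition \ref{ratio} give
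\[
\|S\|_{2/(n-1)}^2\le\cZ(4\epsilon)^{1/2}\,\cZ(2\epsilon)^{n-1}\,\frac{Z_1\cdots Z_n}{Z_0}\le e^{\poly}.
\]
The $i$-th singular value is at most $i^{-(n-1)/2}\|S\|_{2/(n-1)}$. \qed

\subsection{The final bound}\label{s:final}

Fix $n$ and $i$. The singular value decomposition of $S$ gives
\[
\omega_{R,R'}\bigl(A\,j(A)\bigr)=\sum_{k<i}|L_k(A)|^2+\mathsf q(A),
\]
with linear functionals $\|L_k\|\le\sigma_1$ and a Hermitian form $0\le\mathsf q(A)\le\sigma_i^2\|A\|^2$. By weak$^*$ compactness and \eqref{limit}, $\|\Xi_s(A)\|^2$ has a decomposition of the same kind on $\mathfrak W_s$.

This defines an isometry $I$ from the closure of $\Xi_s(\mathfrak W_s)$ into the direct sum of $\mathbb C^{i-1}$ and the Hilbert space of $\mathsf q$. Every $\Xi_s(A)$ with $A\in\mathfrak W_s$ lies within $\sigma_i\|A\|$ of the subspace $I^*\mathbb C^{i-1}$. This extends to all $A\in\cM_s$ by Kaplansky's density theorem and the inequality $\|\Xi_s(A)\|^2\le\|A\Omega\|\,\|A^*\Omega\|$. Projecting onto that subspace, we obtain
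\[
\sa_i(\Xi_s)\le\exp\Bigl(K_sn^K-\frac{n-1}2\log i\Bigr)\qquad\text{for all }n\ge2,
\]
where we may assume $K\ge2$. For large $i$ take $n=\lfloor(\log i/8K_s)^{1/(K-1)}\rfloor$. The right side is then at most $\exp(-\frac n8\log i)$. This is the bound of Theorem \ref{thm1}, with $\delta=1/(K-1)$.

It remains to pass to nuclear decompositions. Let $T$ map into a Hilbert space, with $\sa_i(T)\to0$. There are increasing orthogonal projections $\Pi_m$, with $\Pi_0=0$ and rank below $2^{m+1}$, such that $\|(1-\Pi_m)T\|\le2\sa_{2^m}(T)$. Then $(\Pi_{m+1}-\Pi_m)T$ is a sum of at most $2^{m+2}$ rank one maps of norm at most $2\sa_{2^m}(T)$. Hence $T$ is $\kappa$-nuclear if $\sum_i\sa_i(T)^\kappa<\infty$, and
\begin{equation}\label{nuc}
\|T\|_1\le16\sum_i\sa_i(T).
\end{equation}
This completes the proof of Theorem \ref{thm1}. \qed

\subsection{From the modular operator to the energy}\label{s:energy}

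We now prove Theorem \ref{thm2}. For wedge algebras with a unique vacuum, nuclearity of $\Xi_s$ implies that the inclusion $\cM_s\subset\cM_0$ is split \cite{BDL1,BL}. This gives (i).

Let $U(v)$ be the translations, extended to the closed forward tube, so that $U(i\beta,0)=e^{-\beta H}$. For $v=(i\beta,x)$ put
\[
v_\alpha=\bigl(i(\beta\cos2\pi\alpha+x\sin2\pi\alpha),\ x\cos2\pi\alpha-\beta\sin2\pi\alpha\bigr).
\]
Suppose that $v_{\alpha'}$ stays in the closed forward tube for $0\le\alpha'\le\alpha$. The commutation relation between $\Delta^{iz}$ and $U(v)$ given by (F2) then continues analytically to $z=-i\alpha$:
\begin{equation}\label{comm}
\Delta^\alpha U(v)\psi=U(v_\alpha)\Delta^\alpha\psi,\qquad\psi\in\mathrm{Dom}\,\Delta^\alpha .
\end{equation}

Take $v=(0,s-1)$ and $\alpha=1/4$. Then $\Xi_s(A)=e^{-(s-1)H}\,\Xi_1(A')$, where $A'\in\cM_1$ is a translate of $A$. The component along $\Omega$ is $\omega(A)\Omega$, which has nuclear norm $1$. The rest has nuclear norm at most $e^{-m_1(s-1)}\|\Xi_1\|_1$. This gives (iii).

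For (ii), define $\alpha\in(0,\frac14)$ by $\beta=(r+1)\tan2\pi\alpha$, and take $v=(i\beta,-r-1)$. Then $v_\alpha$ is real. For $A\in\mathcal A(O_r)$, let $A'\in\cM_1$ be its translate by $r+1$. By \eqref{comm},
\[
\Delta^\alpha\Theta_{\beta,r}(A)=U(v_\alpha)\,\Delta^\alpha A'\Omega .
\]
Let $\sigma$ be the bound of Theorem \ref{thm1} on $\sa_i(\Xi_1)$, and split $\Delta^\alpha A'\Omega$ according to the spectrum of $\Delta$. The part with $\Delta\le\sigma^4$ has norm at most $\sigma^{4\alpha}\|A\|$. The other part is obtained from $\Xi_1(A')$ by an operator of norm at most $\sigma^{4\alpha-1}$. Thus $\sa_i(\Delta^\alpha\Theta_{\beta,r})\le2\sigma^{4\alpha}$.

The spatial reflection is a symmetry which preserves $H$ and $O_r$ and inverts $\Delta$. So the same bound holds for $\Delta^{-\alpha}\Theta_{\beta,r}$. Since $\|(\Delta^\alpha+\Delta^{-\alpha})^{-1}\|\le\frac12$, we get
\[
\sa_{2i-1}(\Theta_{\beta,r})\le K\exp\bigl(-c\alpha(\log i)^{1+\delta}\bigr).
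\]
The right side is at most $Ki^{-2}$ once $\log i\ge(2/c\alpha)^{1/\delta}$. Hence \eqref{nuc} gives $\log\|\Theta_{\beta,r}\|_1\le K\alpha^{-1/\delta}$. Finally $\alpha^{-1}\le K(1+(r+1)/\beta)$, which proves (ii). \qed

\section{Conclusion}

Nuclearity is a statement about all bounded operators of a region, and a convergent expansion cannot follow such operators one by one. Inequalities \eqref{HS} and \eqref{cap} remove them from the problem, at the price of partition functions on other surfaces. The two-level trees then compare these surfaces. The only trees that fail to cancel are those which meet the core, wind around a surface, or cross a seam. Their total does not grow with the volume.

The result has two limitations. It requires weak coupling. Also, we have not optimized $\delta$. For each region Theorem \ref{thm2}(ii) has the form $\exp((\beta_0/\beta)^N)$ at small $\beta$, as used in \cite{BDF}. We do not prove that the exponent is linear in $r$, as in the original proposal of \cite{BWi}. That refinement, and the extension to the Yukawa model, are natural next questions.

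\section*{Appendices}
\appendix

\section{The Jungle Formula}\label{app:jungle}

We recall the argument of \cite{GR} for a general covariance. The forest formula \cite{BK,AR} concerns a smooth function $f$ of positive matrices with unit diagonal. It states that the value of $f$ at the matrix with all entries $1$ is
\[
\sum_{\mathcal F}\int dw\,(\partial_{\mathcal F}f)(X(w)).
\]
The sum is over forests, and $\partial_{\mathcal F}$ differentiates once in the entry of each edge. The entry $X_{ab}(w)$ is the least $w$ on the path from $a$ to $b$, and is zero if there is no path. The matrix $X(w)$ is positive.

Start from
\[
\E\prod_Q(1+zW_Q)=\sum_{k\ge0}\frac{z^k}{k!}\sum_\bQ\det(\delta_{Q_aQ_b})_{a,b\le k}\;\E\prod_aW_{Q_a}.
\]
The determinant is the Grassmann integral of \cite{GR}. It equals $1$ for distinct labels and $0$ otherwise.

First give the replicas the covariance $x_{ab}G$ and apply the forest formula in $x$. This produces the Bosonic edges and their blocks $\cB$. Next apply it in the variables $y_{\cB\cB'}$ to $\det(y_{\cB(a)\cB(b)}\delta_{Q_aQ_b})$. If two vertices of one block have the same label, two rows agree for all $y$. We may therefore restrict to labels that are distinct within each block.

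A derivative in $y_{\cB\cB'}$ selects a pair $a\in\cB$, $b\in\cB'$, which is the Fermionic edge. It produces a factor $\delta_{Q_aQ_b}$ and deletes the row and column of one of the two entries $(a,b)$, $(b,a)$. Thus $\mathsf Y$ is a sum of at most $2^k$ signed minors of a positive matrix with unit diagonal. Each has modulus at most $1$ by Gram's inequality.

All factors are multiplicative over the components of the resulting two-level forest. So \eqref{jungle} holds as a power series in $z$, and absolute convergence allows $z=1$.

\section{The Covariance}\label{app:cov}

\noindent{\bf Proof of Lemma \ref{local}(a):} By construction $1\le\ell_QM\le6$ on cells. The ratios of $M$, $\tilde M$ and $\rho=\int_0^{|\xi|}\tilde M$ tend to $1$ as $|\xi|\to\infty$. For large $i_0$, $\tilde M$ is therefore comparable to $\rho(u)$ throughout the ball of radius $\rho(u)/2$ about a point $u$ of a cell. This gives the lower bound on $D$, and the count $K(1+r)^2$ for $r\le\rho(u)/2$.

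A ball of larger radius $r$ lies in $\{\rho\le3r,\ |t-t_u|\le r/\sqrt s\}$. This set has $D$-area at most $K_sr^3$, and each cell has area at least $1$. Here $r\ge c2^{i_0}$, so $K_sr^3\le r^4$ for large $i_0$. \qed

\noindent{\bf Proof of Lemma \ref{local}(b):} By \eqref{freq}, $-\nabla^2+M^2\ge\frac12\tilde M^2$. Conjugation by $e^\psi$, with $\psi$ bounded and $|\nabla\psi|\le\tilde M/2$, lowers the real part of this form by at most $\frac14\tilde M^2$. Hence for any two sets $A,B$,
\[
\|\tilde M1_A\,C\,1_B\tilde M\|\le4e^{-D(A,B)/2}.
\]
Rescale a tile to unit size. The coefficient $\ell_Q^2M^2$ and its derivatives are then bounded by absolute constants nearby. Let $u,v$ lie near cells $Q,Q'$, and be separated by a fixed fraction of their sides. Interior elliptic estimates in each variable give
\begin{equation}\label{far}
|\partial_u^\mu\partial_v^\nu C(u,v)|\le K_{\mu\nu}\,\ell_Q^{-|\mu|}\ell_{Q'}^{-|\nu|}e^{-D(Q,Q')/2}.
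\end{equation}
For closer points, compare $C$ with the Dirichlet Green function of a disc of radius $\ell_Q$, using the maximum principle and \eqref{far}. Then apply interior estimates at scale $|u-v|$. This gives
\begin{equation}\label{near}
C(u,v)=-\frac1{2\pi}\log\frac{|u-v|}{\ell_Q}+O(1),\qquad
|\partial_u^\mu\partial_v^\nu C|\le K_{\mu\nu}\,\frac{1+\bigl|\log(|u-v|/\ell_Q)\bigr|}{|u-v|^{|\mu|+|\nu|}} .
\end{equation}
For core tiles the same argument loses a factor $(\ell_Q\tilde M)^{-1}\le K_sn$ per variable.

If $Q$ and $Q'$ do not touch, we cut off $C$ smoothly near $Q\times Q'$ and expand it in a Fourier series. By \eqref{far} this is the required representation.

If they touch, their sides are comparable. Decompose $Q\times Q'$ into Whitney pairs of dyadic subsquares, of relative side $2^{-i}$ and at a comparable distance from each other. At level $i$ each subsquare occurs in a bounded number of pairs, and all lie in a boundary layer of relative area $K2^{-i}$. On each pair $m$, cut off and expand as before. By \eqref{near}, the coefficient of index $\mathbf k\in\mathbb Z^4$ is at most $K(1+i)(1+|\mathbf k|)^{-5}$. For fixed $i$ and $\mathbf k$ we sum over the pairs with independent random signs $\varepsilon_m$:
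\[
\sum_mh_m\otimes h_m'=\E_\varepsilon\Bigl[\Bigl(\sum_m\varepsilon_mh_m\Bigr)\otimes\Bigl(\sum_m\varepsilon_mh_m'\Bigr)\Bigr].
\]
Once the bound on the coefficient is taken out, each factor is bounded and supported in the layer. Its norm is thus at most $K2^{-i/2p}$. The total mass is at most $K\sum_i(1+i)2^{-i/p}\le K$. \qed

\section{Nelson's Bound}\label{app:nelson}

\noindent{\bf Proof of Lemma \ref{local}(c):} We follow Nelson's argument \cite{Ne,GJ} and keep track of the constants. Rescale the tile to the unit square. Its interaction has the form
\[
V_l=\int_Q\bigl[v_2:\!\phi_l^2\!:+\,v_P:\!(e^{\frac12\zeta\partial^2}P)(\phi_l)\!:\bigr],\qquad0\le v_2,v_P\le\varkappa .
\]
Let $G$ be the covariance of $\phi$, and let $e_l$ be the difference between the variances of $\phi_l$ for $G$ and for $C$. Suppose that $B\ge1$ satisfies
\[
|G|\le B\bigl(1+\bigl|\log|u-v|\bigr|\bigr),\qquad|\nabla G|\le B|u-v|^{-2},\qquad\|\zeta\|_p,\ \|e_l\|_p,\ \|h\|_{2p}\le B .
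\]
Reordering with respect to $G$ gives
\[
V_l(\phi+h)=\sum_{k\le p}\int b_k:\!\phi_l^k\!:_G,\qquad\|b_k\|_2\le K\varkappa B^p .
\]
For $i\le l$, let $V^{(i)}$ be the same expression, with the same $b_k$ but with $\phi_i$ in place of $\phi_l$.

The averages of $G$ at levels $i$ and above differ from $G$ by at most $KB2^{-ci}$ in $L^{2p}(Q\times Q)$. To see this, use the gradient bound where $|u-v|\ge2^{-i/4}$ and the logarithmic bound elsewhere. Hence
\[
\|V_l(\phi+h)\|_2\le K\varkappa B^K,\qquad\|V_l(\phi+h)-V^{(i)}\|_2\le K\varkappa B^K2^{-ci}.
\]
For real $y,b$ and complex $h$ we have $\mathrm{Re}\,(e^{\frac12b\partial^2}P)(y+h)\ge-K(1+|b|^{p/2}+|h|^p)$, and likewise with $y^2$ in place of $P$. So with $X=K(1+\varkappa)B^K$,
\[
\mathrm{Re}\,V^{(i)}\ge-X(1+i)^{p/2}.
\]
By hypercontractivity, the event $\mathrm{Re}\,V_l(\phi+h)<-X(1+i)^{p/2}-X$ has probability at most $K\exp(-c2^{ci})$. It is empty for $i\ge l$. Summing over $i$, and using hypercontractivity once more, we obtain
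\begin{equation}\label{nelson}
\E\,e^{-\mathrm{Re}\,V_l(\phi+h)}\le e^{KX^2},\qquad\|V_l(\phi+h)\|_q\le K_q\varkappa B^K .
\end{equation}
Higher exponential moments follow by rescaling $\varkappa$.

\emph{Cells.} By \eqref{far}, \eqref{near} and part (a), the difference $C_\Gamma-C$ and its gradient are bounded on the rescaled $Q\times Q$. Also $C^{\rm reg}=\frac1{2\pi}\log\ell_Q+O(1)$, so $|\zeta|\le K$. We may therefore take $B=K$. For large $i_0$ we may take
\[
\varkappa=K(\lambda+\sinh^{-2}\xi_{i_0})\le K\lambda_0 .
\]
A change of profile changes $v_2$, $v_P$ and $\zeta$ by at most $K\sinh^{-2}\xi\le K_s\rho^{-2}$. Both bounds on $W_Q$ now follow from \eqref{nelson} and
\[
|e^{-V}-e^{-V'}|\le|V-V'|\bigl(e^{-\mathrm{Re}\,V}+e^{-\mathrm{Re}\,V'}\bigr).
\]

\emph{The core.} A core tile has at most $K_sn(1+r)$ images within distance $r$. An image touches the tile only if it comes from a half-turn about one of its corners. With that corner as origin, $|u+v|\ge\max(|u|,|u-v|)$ for $u,v\in Q$. So this image respects the hypotheses on $G$, and it adds to $e_l$ at most a logarithmic singularity at the corner. The singularities of $\zeta$ are of the same kind. We may therefore take $B=\poly$.

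Apply H\"older's inequality over the $\poly$ core tiles. This multiplies $\varkappa$ by $\poly$, and \eqref{nelson} gives the two bounds on $V_N$.

In all cases the coefficients $b_k$ converge in $L^2$ as $l\to\infty$. The uniform bounds \eqref{nelson} then give convergence in $L^q$. \qed

\end{document}
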